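\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cc}{\mathbb C}
\newcommand{\caA}{\mathcal A}
\newcommand{\caD}{\mathcal D}
\newcommand{\caE}{\mathcal E}
\newcommand{\caG}{\mathcal G}
\newcommand{\caH}{\mathcal H}
\newcommand{\caK}{\mathcal K}
\newcommand{\caL}{\mathcal L}
\newcommand{\caM}{\mathcal M}
\newcommand{\caR}{\mathcal R}
\newcommand{\caS}{\mathcal S}
\newcommand{\caV}{\mathcal V}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fI}{\mathfrak I}
\newcommand{\fJ}{\mathfrak J}
\newcommand{\vv}{{\boldsymbol v}}
\newcommand{\uu}{{\boldsymbol u}}
\newcommand{\Tr}{\operatorname{Tr}}
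\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\Mat}{\operatorname{M}}
\newcommand{\ClassA}{\mathrm{ClassA}}
\newcommand{\ClassB}{\mathrm{ClassB}}
\newcommand{\nn}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A characterization of all gapped frustration-free spin chains with bounded degeneracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a necessary and sufficient condition on an arbitrary tuple of matrices for its matrix product spaces to be the ground state spaces of a gapped Hamiltonian on open chains. Ogata's $\ClassA$ is a special case. We also show that the ground state spaces of every translation invariant frustration-free chain with bounded degeneracy are exactly matrix product spaces of a fixed bond dimension. Such a chain is therefore gapped, or gapped above finitely many exponentially small eigenvalues, or has arbitrarily many eigenvalues of size $O(N^{-2})$. Which case occurs is decidable.
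\end{abstract}

\section{Introduction}

Matrix product states (MPS) are the main source of quantum spin chains with a provable spectral gap. A tuple of matrices defines a sequence of subspaces and a parent Hamiltonian. One then has to show that these subspaces are the ground state spaces and that there is a gap above them. This was done for injective tuples in \cite{FNW}, for several injective blocks in \cite{N}, and for the PVBS models, whose two edges differ, in \cite{BN}. Ogata \cite[Theorem 1.18]{O1} proved it for $\ClassA$, a family of triangular tuples with one bulk state and asymmetric edges, and determined their ground state structure.

Ogata also proved a partial converse \cite{O2}. If a gapped frustration-free chain has bounded degeneracy, a unique bulk ground state, and edge states satisfying two further hypotheses, then its ground state projections are exponentially close to those of a $\ClassA$ model. The resulting phases are studied in \cite{O3}. Matsui \cite{M} had shown that the bulk states of such chains are MPS. More recently, Garre-Rubio, Turzillo and Moln\'ar \cite{GTM} gave a sufficient condition for the intersection property, which also covers gapless models such as that of the W state. A canonical form for MPS with a boundary is developed in \cite{FAPC}. Bravyi and Gosset \cite{BG} decided the gap question completely for frustration-free nearest neighbour chains of qubits, and asked about higher spin. For general chains the question is undecidable \cite{BCLP}.

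Two questions remain. Which tuples give gapped parent Hamiltonians? Which Hamiltonians arise in this way, without approximation? We answer both. For the first, we define $\ClassB$ by two conditions of linear algebra and show that they are necessary and sufficient. No triangular structure is prescribed, and we allow several bulk states, periodic ones, domain walls and zero diagonal blocks. For the second, we show that bounded degeneracy alone gives an exact MPS description. This removes four of the five hypotheses of \cite{O2}, including the gap, as well as the error term. The tuple obtained need not belong to $\ClassA$.

Together these results settle the gap question for all translation invariant frustration-free chains with bounded degeneracy, for any spin and any finite range. We do not treat unbounded degeneracy, which no fixed tuple can describe. In the gapless cases we prove upper bounds on the low eigenvalues, but no lower bounds.

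Conventions are listed in Appendix \ref{app:not}, and the results that we quote in Appendix \ref{app:facts}.

\subsection{Hamiltonians and ground state structures}

Fix $n\ge2$ and put $F_N=(\cc^n)^{\otimes N}$. The product basis of $F_N$ is written $\psi_w$, where $w$ runs over the words of length $N$ in $1,\dots,n$. Let $\caA_\Lambda$ be the algebra of observables in $\Lambda\subset\mathbb Z$, and let $\tau_x$ be the shift. For $0\le h\in\caA_{[1,m]}$ put
\[
h_x=\tau_{x-1}(h),\qquad H^h_N=\sum_{x=1}^{N-m+1}h_x .
\]
We say that $h$ has \emph{bounded degeneracy} if $\ker H_N^h\neq0$ for all $N\ge m$ and $\sup_N\dim\ker H^h_N<\infty$. This includes frustration-freeness. We call $H^h$ \emph{gapped} if the smallest nonzero eigenvalue of $H^h_N$ is bounded below by a positive constant for all large $N$.

For an infinite interval $\Lambda$, let $\caS_\Lambda(h)$ be the set of states on $\caA_\Lambda$ that vanish on every $h_x$ supported in $\Lambda$. These are the weak-$*$ limit points of finite volume ground states, as in \cite{O1}.

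\subsection{The parent Hamiltonians}

Make $F=\bigoplus_{N\ge0}F_N$ an algebra under the tensor product. A tuple $\vv=(v_1,\dots,v_n)\in\Mat_k^{\times n}$ defines a representation $\pi_\vv$ of $F$ by $\pi_\vv(\psi_w)=v_w$, the product of the $v_\mu$ along $w$. Put
\[
\caK_N(\vv)=\pi_\vv(F_N),\quad
\Gamma_{N,\vv}(X)=\sum_{|w|=N}\Tr(Xv_w^*)\psi_w,\quad
\caG_{N,\vv}=\Ran\Gamma_{N,\vv}.
\]
Since $\Gamma_{N,\vv}$ is the adjoint of $\pi_\vv|_{F_N}$, the space $\caG_{N,\vv}$ is the orthogonal complement of $F_N\cap\ker\pi_\vv$. We call $\vv$ \emph{non-nilpotent} if all these spaces are nonzero.

Let $G_\Lambda$ be the projection onto $\caG_{|\Lambda|,\vv}$, placed on the interval $\Lambda$. The \emph{parent Hamiltonian} $H^{m,\vv}$ is $H^h$ for $h=1-G_{[1,m]}$. Let $m_\vv$ be the least $m$ such that $\ker H^{m,\vv}_N=\caG_{N,\vv}$ for all $N\ge m$, and put $m_\vv=\infty$ if there is none. The \emph{intersection property} means $m_\vv<\infty$. We say that $\vv$ \emph{represents} $h$ if $\ker H_N^h=\caG_{N,\vv}$ for all large $N$.

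\subsection{$\ClassB$}\label{ss:class}

A nonzero tuple is \emph{irreducible} if it has no nontrivial invariant subspace. Two tuples are \emph{equivalent} if one is similar to a nonzero multiple of the other.

Let $\vv$ be non-nilpotent. Bring it to block triangular form with irreducible or zero diagonal blocks. From each equivalence class of irreducible blocks choose one tuple, normalized by $\sum_\mu u_\mu u_\mu^*=1$. Their direct sum $\uu$, acting on a space $U$, is the \emph{bulk tuple} of $\vv$.

By Lemma \ref{lem:pf} there are an orthogonal decomposition $U=\bigoplus_{\alpha\in\Omega}U_\alpha$, with projections $e_\alpha$, and a permutation $\theta$ of $\Omega$ such that, for large $N$,
\begin{equation}\label{eq:MN}
\caK_N(\uu)=\caM_N:=\bigoplus_{\alpha}e_\alpha B(U)e_{\theta^N\alpha}.
\end{equation}
Fix $d$ such that $\theta^d=\mathrm{id}$ and \eqref{eq:MN} holds for $N\ge d$. Fix $z\in F_d$ with $\pi_\uu(z)=1$, and put $Z=\pi_\vv(z)$. Let $P$ be the spectral idempotent of $Z$ for its nonzero eigenvalues. We write $Z^{-1}$ for the inverse of $Z$ on $\Ran P$, extended by zero on $\ker P$. Put
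\[
\caL=\bigcup_{j\ge1}\caK_{jd}(\vv)Z^{-j},\qquad
\caR=\bigcup_{j\ge1}Z^{-j}\caK_{jd}(\vv),\qquad
\caE=P\caL=\caR P .
\]

Lemma \ref{lem:E} shows the following. The unions are reached at $j=k^2$. The space $\caE$ is an algebra with unit $P$, and $\caL$ and $\caR$ are a right and a left $\caE$-module. The map $\sigma(y)=ZyZ^{-1}$ is an automorphism of $\caE$. The formula
\[
\chi\bigl(P\pi_\vv(a)Z^{-j}\bigr)=\pi_\uu(a),\qquad a\in F_{jd},
\]
defines a homomorphism $\chi:\caE\to\caM_0$ with $\chi\circ\sigma=\chi$.

Write $\caE=\caE^-\oplus\caE^0\oplus\caE^+$ for the spectral subspaces of $\sigma$ belonging to the eigenvalues of modulus $<1$, $=1$ and $>1$. Then $\caE^\pm\subset\ker\chi$. One should think of $\ker\chi$ as the zero-energy defects of the bulk. Those in $\caE^-$ are pushed to the left end of the chain, and those in $\caE^+$ to the right end.

Let $U_\alpha^*$ be the space of row vectors dual to $U_\alpha$. Define spaces of linear maps
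\begin{align*}
W_\alpha&=\{\varphi:\caL\to U_\alpha^*\mid \varphi(xy)=\varphi(x)\chi(y)\text{ for } x\in\caL,\ y\in\caE^0\oplus\caE^+\},\\
W'_\alpha&=\{\varphi:\caR\to U_\alpha\mid \varphi(yx)=\chi(y)\varphi(x)\text{ for } x\in\caR,\ y\in\caE^0\oplus\caE^-\},
\end{align*}
and the numbers
\[
\ell_\alpha=\dim W_\alpha,\qquad r_\alpha=\dim W'_\alpha,\qquad
\nu(N)=\sum_{\alpha\in\Omega}\ell_\alpha\, r_{\theta^N\alpha}.
\]

\begin{defn}[$\ClassB$]
A non-nilpotent tuple $\vv$ belongs to $\ClassB$ if it satisfies the following two conditions.
\begin{description}
\item[Condition B1.] $\ker\chi=\caE^-\caE+\caE\caE^+$.
\item[Condition B2.] $\dim\caK_N(\vv)=\nu(N)$ for all large $N$.
\end{description}
\end{defn}

B1 says that every defect can escape to an end of the chain. B2 says that the states of the two ends can be chosen independently. Propositions \ref{prop:loc} and \ref{prop:edge} show that neither condition depends on $d$ or $z$.

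\begin{ex}
Let $0<\lambda<1$. Let $E$ be the unital algebra generated by $a,c$ with $a^2=c^2=0$ and one of the further relations below. Let $v_1$ be the automorphism $a\mapsto\lambda a$, $c\mapsto\lambda^{-1}c$ of $E$. Put $v_2=av_1$ and $v_3=cv_1$, where $E$ acts on itself from the left. Then $\caK_N(\vv)=Ev_1^N$ for $N\ge2$, and the intersection property holds by (F2). With $Z=v_1$ we get $\caL=\caR=\caE=E$, $\caE^-=\cc a$ and $\caE^+=\cc c$.
\begin{enumerate}
\item If $ca=0$, then B1 holds and $\ell=r=2$, $\dim E=4$. So $\vv\in\ClassB$.
\item If $ac=0$, then $ca\in\ker\chi$ violates B1. The two defects form a bound pair that moves freely.
\item If $ac=ca=0$, then B1 holds, but $\dim E=3<4=\ell r$. So B2 fails.
\end{enumerate}
The first two tuples have the same diagonal blocks and the same degeneracy.
\end{ex}

\begin{ex}
Let $v_1=e_{11}$ and $v_2=e_{12}+\lambda e_{22}$ in $\Mat_2$, with $\lambda\ne0$. Take $Z=v_1+v_2$. Then $\caL=\caR=\caE$ is the algebra of upper triangular matrices, and $\sigma(e_{12})=\lambda^{-1}e_{12}$. One finds that $\vv\in\ClassB$ exactly when $|\lambda|\ne1$, and then $\nu=3$. There are two bulk states, so this model is outside $\ClassA$.

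The tuple $(e_{22},e_{12})$ has one bulk state, $\ell=2$ and $r=1$. It is in $\ClassB$, but it violates (v) of \cite[Theorem 1.18]{O1}.
\end{ex}

\subsection{The main results}

\begin{thm}\label{thm:main}
For a non-nilpotent tuple $\vv$ the following are equivalent.
\begin{enumerate}
\item[(a)] $\vv\in\ClassB$.
\item[(b)] $m_\vv<\infty$, and $H^{m,\vv}$ is gapped for every $m\ge m_\vv$.
\item[(c)] $m_\vv<\infty$, and $H^{m,\vv}$ is gapped for some $m\ge m_\vv$.
\end{enumerate}
\end{thm}

In particular $\ClassA\subsetneq\ClassB$, and no larger class has the intersection property together with a gap.

\begin{thm}\label{thm:rep}
If $0\le h\in\caA_{[1,m]}$ has bounded degeneracy, there is a tuple $\vv$ with $\ker H^h_N=\caG_{N,\vv}$ for all $N\ge m$.
\end{thm}

We list the eigenvalues of an operator increasingly, with multiplicity, as $\lambda_1\le\lambda_2\le\cdots$.

\begin{thm}\label{thm:tri}
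Let $h$ have bounded degeneracy, and let $\vv$ represent $h$.
\begin{enumerate}
\item[(i)] If B1 fails, then for every $p$ there is $C_p$ such that $\lambda_p(H_N^h)\le C_pN^{-2}$ for all large $N$.
\item[(ii)] If B1 holds, there are $\gamma,C>0$ and $0<s<1$ such that, for all large $N$,
\[
\lambda_{\nu(N)}(H_N^h)\le Cs^N,\qquad \lambda_{\nu(N)+1}(H^h_N)\ge\gamma .
\]
\end{enumerate}
Thus $H^h$ is gapped if and only if $\vv\in\ClassB$. If B1 holds and B2 fails, the gap is at most $Cs^N$ for infinitely many $N$.
\end{thm}

The next theorem gives the counterparts of (iii), (vi)--(ix) and the first estimate in (iv) of \cite[Theorem 1.18]{O1}. It needs only B1.

\begin{thm}\label{thm:gs}
Let $\vv$ represent $h$ and satisfy B1.
\begin{enumerate}
\item[(i)] $\caS_{\mathbb Z}(h)$ is a simplex with extreme points $\omega_\alpha$, $\alpha\in\Omega$. They satisfy $\omega_\alpha\circ\tau_1=\omega_{\theta\alpha}$ and have exponentially decaying correlations.
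\item[(ii)] There is an affine bijection $\Xi$ from the density matrices $D=\bigoplus D_\alpha$ in $\bigoplus_\alpha\Mat_{\ell_\alpha}$ onto $\caS_{[1,\infty)}(h)$. The state $\Xi(D)$ is a factor state if and only if exactly one $D_\alpha$ is nonzero.
\item[(iii)] For all $D$, all $N$ and all $O\in\caA_{[1,\infty)}$,
\[
\Bigl|\Xi(D)(\tau_N(O))-\sum_\alpha(\Tr D_\alpha)\,\omega_{\theta^N\alpha}(O)\Bigr|\le Cs^N\nn O .
\]
\item[(iv)] On $\caA_{[1,N/4]}$, the normalized trace over the lowest $\nu(N)$ eigenvectors of $H_N^h$ differs in norm by at most $Cs^N$ from $\Xi\bigl(\nu(N)^{-1}\bigoplus_\alpha r_{\theta^N\alpha}1_{\ell_\alpha}\bigr)$.
\end{enumerate}
The reflected statements hold at the other end, with $\ell$ and $r$ interchanged.
\end{thm}

\begin{cor}\label{cor:dec}
There is an algorithm which, given $h\ge0$ with algebraic entries and bounded degeneracy, decides whether B1 and B2 hold for a tuple representing $h$. In particular it decides whether $H^h$ is gapped. No bound on the degeneracy has to be supplied.
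\end{cor}

Section \ref{sec:bulk} treats the bulk tuple and an expansion used throughout. Theorem \ref{thm:rep} is proved in Section \ref{sec:rep}. Sections \ref{sec:loc} and \ref{sec:edge} identify the meaning of B1 and of $\ell_\alpha,r_\alpha$. Theorems \ref{thm:main} and \ref{thm:tri} are proved in Section \ref{sec:spec}, and the remaining statements in Section \ref{sec:gs}.

\section{The bulk tuple and the graded algebra}\label{sec:bulk}

\subsection{Spectral analysis of the bulk}

In this subsection $\uu$ is any finite direct sum of inequivalent normalized irreducible tuples, and $T(X)=\sum_\mu u_\mu Xu_\mu^*$. The two lemmas are essentially those of \cite{FNW,N}. We include proofs because we need the periodic case at every length.

\begin{lem}\label{lem:pf}
There are $U_\alpha$ and $\theta$ with $u_\mu\in\caM_1$, and a matrix $\rho>0$ commuting with the $e_\alpha$, such that $\Tr\rho e_\alpha=1$, $\sum_\mu u_\mu^*\rho u_\mu=\rho$ and
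\begin{equation}\label{eq:T}
\Bigl\lVert T^N(X)-\sum_\alpha\Tr(\rho e_{\theta^N\alpha}X)e_\alpha\Bigr\rVert\le Cs^N\nn X .
\end{equation}
For $X,Y\in\caM_N$,
\begin{equation}\label{eq:gram}
\bigl|\ip{\Gamma_{N,\uu}(X)}{\Gamma_{N,\uu}(Y)}-\Tr(\rho X^*Y)\bigr|\le Cs^N\nn X\nn Y .
\end{equation}
In particular \eqref{eq:MN} holds for large $N$.
\end{lem}

\begin{proof}
Take the cyclic projections and suitably scaled invariant densities of the summands from (F1). Suppose $T(X)=\lambda X$ with $|\lambda|=1$. Then
\[
\sum_\mu(u_\mu X-\lambda Xu_\mu)(u_\mu X-\lambda Xu_\mu)^*=T(XX^*)-XX^* .
\]
The right side has zero expectation in $\rho$, so $u_\mu X=\lambda Xu_\mu$. By Schur's lemma $X$ does not connect different summands. By (F1) it lies in the span of the $e_\alpha$. Since $T$ is a contraction and $T(e_{\theta\alpha})=e_\alpha$, we obtain \eqref{eq:T}.

The inner product in \eqref{eq:gram} equals $\sum_{i,j}\langle i|T^N(X^*|i\rangle\langle j|Y)|j\rangle$. Inserting \eqref{eq:T} gives \eqref{eq:gram}.
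\end{proof}

Let $B_\Lambda$ be the projection onto $\caG_{|\Lambda|,\uu}$, placed on $\Lambda$.

\begin{lem}\label{lem:bgap}
There are a multiple $m_0$ of $d$ and $\gamma_0>0$ such that, with $b_x=1-B_{[x,x+m_0-1]}$,
\begin{equation}\label{eq:bgap}
\gamma_0(1-B_\Lambda)\le\sum_{x:\,[x,x+m_0-1]\subset\Lambda}b_x\qquad(|\Lambda|\ge m_0).
\end{equation}
\end{lem}

\begin{proof}
We have $1\in\caK_d(\uu)$ and $\caK_{N+d}(\uu)=\caK_N(\uu)$ for $N\ge d$. So $\uu$ has the intersection property by (F2). For large $m$ consider
\[
\Phi=\sum_{|c|=r}\Gamma_{l+m,\uu}(X_c)\otimes\psi_c,\qquad
\Psi=\sum_{|a|=l}\psi_a\otimes\Gamma_{m+r,\uu}(Y_a),
\]
where $X_c\in\caM_{l+m}$ and $Y_a\in\caM_{m+r}$. By \eqref{eq:gram} and the Cauchy--Schwarz inequality,
\begin{align*}
\ip\Phi\Psi&=\sum_{a,c}\ip{\Gamma_{m,\uu}(u_a^*X_c)}{\Gamma_{m,\uu}(Y_au_c^*)}\\
&=\Tr\Bigl[\Bigl(\sum_cX_c\rho u_c\Bigr)^*\sum_au_aY_a\Bigr]+O(s^m)\nn\Phi\nn\Psi ,
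\end{align*}
uniformly in $l$ and $r$.

Suppose $\Phi\perp\caG_{l+m+r,\uu}$. The choice $Y_a=u_a^*Y$ gives $\Psi=\Gamma_{l+m+r,\uu}(Y)$ and $\sum_au_aY_a=Y$. Hence $\nn{\sum_cX_c\rho u_c}\le Cs^m\nn\Phi$. For general $\Psi$ we have $\nn{\sum_au_aY_a}\le C\nn\Psi$, and so $|\ip\Phi\Psi|\le Cs^m\nn\Phi\nn\Psi$. This is the overlap estimate required in (F2).
\end{proof}

\subsection{Expansion into monomials}

Let $0\ne\caD_N\subset F_N$ be subspaces of bounded dimension with $\caD_{N+M}\subset\caD_N\otimes\caD_M$. Then $\fI=\bigoplus_N\caD_N^\perp$ is a graded ideal of $F$. Put $\fA=F/\fI$. Its component $\fA_N\simeq\caD_N$ carries the quotient Hilbert norm, and $\nn{ab}\le\nn a\nn b$ for homogeneous $a,b$. We use two cases.

In the first case $\caD_N=\caG_{N,\vv}$, so that $\fA_N\simeq\caK_N(\vv)$, and $\uu$ is the bulk tuple of $\vv$.

In the second case $\caD_N=\ker H^h_N$ for $N\ge m$ and $\caD_N=F_N$ for $N<m$, where $h$ has bounded degeneracy. Here $\uu$ is the sum of normalized representatives of all classes of irreducible tuples that annihilate $\fI$. There are finitely many classes. Indeed, for any finite family, Lemma \ref{lem:pf} bounds the number of summands by $\dim\caM_N\le\dim\fA_N$ with $N$ large.

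In both cases $\pi_\uu$ factors through $\fA$. Let $\fJ\subset\fA$ be the ideal spanned by the homogeneous elements of positive degree in $\ker\pi_\uu$. Then
\begin{equation}\label{eq:nil}
\fJ^\kappa=0\qquad\text{for some }\kappa .
\end{equation}
In the first case $\kappa=k$ works, by triangularity. In the second case $\fJ$ is killed by every finite dimensional irreducible representation of $\fA$, so (F3) applies. This also shows that at least one class exists, because $\fA$ is infinite dimensional.

Choose $d$ and $z$ as in Subsection \ref{ss:class}, and put $\fA'=\bigoplus_j\fA_{jd}$. A \emph{monomial} is a product
\[
c_1z^{j_1}c_2z^{j_2}\cdots c_pz^{j_p},\qquad p\le\kappa,\quad c_i\in\fA_0\cup\fA_d\cup\fA_{2d},\quad\nn{c_i}\le1 .
\]

\begin{lem}\label{lem:exp}
For $j\ge1$ the following hold.
\begin{enumerate}
\item $\nn{z^j}\le Cj^\kappa$. Hence monomials of degree $jd$ have norm at most $Cj^C$.
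\item Every $a\in\fA_{jd}$ is a linear combination of monomials of degree $jd$, with coefficients of total modulus at most $Cj^\kappa\nn a$.
\item Let $\pi$ be a finite dimensional left or right action of $\fA'$ in which $z$ has spectral radius at most $r$, where $r>0$. Then $\sum_{|w|=jd}\nn{\pi(\psi_w)}^2\le Cj^Cr^{2j}$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:gram}, the maps $\pi_\uu:F_{jd}\to\caM_0$ are uniformly bounded and have uniformly bounded right inverses.

1. Choose $z_i\in\fA_{id}$ with $\pi_\uu(z_i)=1$, $\nn{z_i}\le C$ and $z_0=1$. Then
\[
z^j=z_j+\sum_{i=1}^jz^{j-i}(zz_{i-1}-z_i).
\]
The brackets are bounded and belong to $\fJ$. Substitute the same formula for $z^{j-i}$, and repeat. By \eqref{eq:nil} the process ends after $\kappa$ steps.

2. Fix a linear right inverse $\varsigma:\caM_0\to\fA_d$ of $\pi_\uu$. For $a\in F_{jd}$ put $\Theta(a)=\varsigma(\pi_\uu(a))z^{j-1}$, and put $\Theta(1)=1$. For $a=a_1\cdots a_j$ with $a_i\in F_d$ we have, in $\fA$,
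\[
a-\Theta(a)=\sum_{i=1}^ja_1\cdots a_{i-1}\bigl[a_i\Theta(a_{i+1}\cdots a_j)-\Theta(a_i\cdots a_j)\bigr].
\]
The bracket equals $\delta(a_i\cdots a_j)z^{(j-i-1)_+}$. Here $\delta$ is a linear map into $\fJ_{2d}$, or into $\fJ_d$ if $i=j$. It is a fixed linear map composed with $1_{F_d}\otimes\pi_\uu$, so its norm is bounded uniformly in $i$ and $j$.

Expand $(1\otimes\delta)(a)$ in an orthonormal basis $t_\iota$ of $\fJ_{2d}$ or $\fJ_d$. For every $a\in F_{jd}$ this gives
\[
a=\Theta(a)+\sum_{i,\iota}a^{(i,\iota)}t_\iota z^{(j-i-1)_+},\qquad a^{(i,\iota)}\in F_{(i-1)d},\quad\nn{a^{(i,\iota)}}\le C\nn a .
\]
Apply this again to each $a^{(i,\iota)}$. Terms with $\kappa$ factors $t_\iota$ vanish, and the claim follows.

3. A monomial of degree $jd$ acts with norm at most $Cj^Cr^j$. By 2, the linear map $\pi|_{F_{jd}}$ obeys a bound of the same form. Its rank is bounded, so its Hilbert--Schmidt norm obeys such a bound too.
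\end{proof}

\section{Representation of the ground state spaces by matrices}\label{sec:rep}

In this section we prove Theorem \ref{thm:rep}, working in the second case above. We first place the ground state spaces inside a larger matrix product family.

\begin{lem}\label{lem:cover}
There are a tuple $\vv'$ and $K\ge1$ such that $\caD_N\subset\caG_{N-K,\vv'}\otimes F_K$ for all $N>K$.
\end{lem}

\begin{proof}
Let $p=\sup_N\dim\fA_N$, and let $c\in\fA$ be homogeneous. The $p+1$ elements $z^icz^{p-i}$, $0\le i\le p$, have the same degree. So one of them is a combination of those with smaller $i$. Multiplying this relation by powers of $z$ on both sides and using induction, we get
\[
\cc[z]\,c\,z^p\subset\sum_{i<p}z^ic\,z^p\,\cc[z].
\]
By Lemma \ref{lem:exp}, $\fA$ is spanned by products of at most $\kappa$ factors $cz^j$ with $\deg c\le3d$. Applying the inclusion from right to left shows that $\fA z^p$ is a finitely generated right $\cc[z]$-module.

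Choose homogeneous generators $c_1=z^p,c_2,\dots,c_q$ of this module, and write
\begin{equation}\label{eq:cert1}
\psi_\mu c_i=\sum_j(v'_\mu)_{ji}\,c_jz^{e(i,j)} .
\end{equation}
The exponents are determined by the degrees, and $(v'_\mu)_{ji}=0$ if no exponent fits. This defines $\vv'$. Iterating \eqref{eq:cert1}, we see that a homogeneous $a\in F$ with $\pi_{\vv'}(a)=0$ satisfies $ac_i=0$ for all $i$. Hence $a\fA z^p=0$.

Every monomial of sufficiently high degree contains $z^p$ as a factor. So for some $K$,
\begin{equation}\label{eq:cert2}
\fA_K\subset\fA z^p\fA .
\end{equation}
Thus $(F_{N-K}\cap\ker\pi_{\vv'})\otimes F_K\subset\fI$. Take orthogonal complements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rep}]
We use rational sequences, defined in (F4). By Lemma \ref{lem:cover} there are finitely many rational sequences $f^{(i)}$ such that the vectors $f_N^{(i)}$ span a space containing $\caD_N$, for $N>K$. Put $M_N=(\ip{f_N^{(i)}}{H^h_Nf_N^{(j)}})_{ij}$. Since $H_N^h\ge0$,
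\[
\caD_N=\Bigl\{\sum_iX_if^{(i)}_N\ \Big|\ M_NX=0\Bigr\}\qquad(N>\max\{K,m\}).
\]
Contracting the tensors writes each entry of $M_N$ as $\sum_{x+y=N-m}\ip{\xi}{S^xS_hS^y\xi'}$, with fixed matrices $S,S_h$ and fixed vectors $\xi,\xi'$. So the entries of $M_N$, and hence all its minors, are linear recurrence sequences.

By (F4) we can divide the integers into residue classes on which each minor is either eventually zero or eventually nonzero. Fix a class, and let $r$ be the eventual rank of $M_N$ on it. Choose a minor of order $r$ that is eventually nonzero. Cramer's rule gives vectors $X_N$, whose entries are zero or signed minors of order $r$, that eventually span $\ker M_N$. They belong to $\ker M_N$ as soon as all minors of order $r+1$ vanish.

Multiply $\sum_i(X_N)_if^{(i)}_N$ by the indicator function of the class, which is a linear recurrence sequence. Do this for all classes, set finitely many initial terms to zero, and add finitely supported sequences for small $N$. We obtain finitely many rational sequences $g^{(i)}$ such that the $g_N^{(i)}$ span $\caD_N$ for every $N$.

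Regard $g^{(i)}$ as the linear functional $a\mapsto\sum_N\ip{g_N^{(i)}}{a_N}$ on $F$. By rationality, the functionals $a\mapsto g^{(i)}(ac)$ with $c\in F$ span a finite dimensional space. The algebra $F$ acts on it by $(c\cdot g)(a)=g(ac)$. Let $\vv$ be the tuple of this action.

The $g^{(i)}$ vanish on the two-sided ideal $\fI$, so $\pi_\vv(\fI)=0$. Conversely, if $a\in F_N$ and $\pi_\vv(a)=0$, then $g^{(i)}(a)=0$ for all $i$, so $a\perp\caD_N$. Hence $\caG_{N,\vv}=\caD_N$.
\end{proof}

\begin{rem}
Piontkovski \cite{Pi} found the connection between algebras of linear growth and the Skolem--Mahler--Lech theorem. His Question 1.1 asks whether every finitely presented connected graded algebra with bounded Hilbert function has a rational Hilbert series. He settled this in positive characteristic, and for a family of examples in characteristic zero.

Theorem \ref{thm:rep} gives the answer yes in characteristic zero. The finitely many coefficients of the relations generate a field that embeds in $\cc$. If the algebra is infinite dimensional and generated in degree one, Theorem \ref{thm:rep} shows that its Hilbert function is eventually the rank of $\Gamma_{N,\vv}^*\Gamma_{N,\vv}$. This is eventually periodic by (F4). In general, replace each generator of degree $e$ by a string of $e$ new letters, and kill all two-letter words that occur in no concatenation of these strings. This changes the Hilbert series $H$ into $p_1+p_2H$, with polynomials $p_1$ and $p_2\ne0$.
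\end{rem}

\section{Condition B1 and the localization of defects}\label{sec:loc}

From now on $\vv\in\Mat_k^{\times n}$ is non-nilpotent and $\caD_N=\caG_{N,\vv}$. We identify an element of $\fA_N$ with its matrix in $\caK_N(\vv)$. Homogeneous elements of $\fA$ always carry the quotient norm, and elements of $\caL$ the matrix norm. Note that $B_\Lambda\le G_\Lambda$. Put
\[
\varepsilon(l)=\nn{b_1G_{[1-l,m_0+l]}} .
\]
This is nonincreasing in $l$. It measures how far a ground state can differ from the bulk at distance $l$ from the ends. In this section we prove the following proposition.

\begin{prop}\label{prop:loc}
If B1 holds, then $\varepsilon(l)\le Cs^l$. If B1 fails, then $\varepsilon(l)\ge l^{-C}$ for all large $l$.
\end{prop}

\begin{lem}\label{lem:E}
The statements about $\caL,\caR,\caE,\sigma,\chi$ in Subsection \ref{ss:class} hold. The map $\chi$ extends to $\caL$ by $\chi(aZ^{-j})=\pi_\uu(a)$, $a\in\fA_{jd}$, and $\chi(xy)=\chi(x)\chi(y)$ for $x\in\caL$, $y\in\caE$.

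Moreover, there is $g\ge\max\{k,m_0/d\}$ with the following property. For $y\in\caE$ and $i\ge g$, the matrix $yZ^i$ defines an element $[y]_i\in\fA_{id}$, and
\[
\pi_\uu([y]_i)=\chi(y),\qquad\nn{[y]_i}\le Ci^C\nn y .
\]
\end{lem}

\begin{proof}
The spaces $\caL_j=\caK_{jd}(\vv)Z^{-j}$ increase, and $\caL_{j+1}=\caK_d(\vv)\caL_jZ^{-1}$. So they are constant from $j=k^2$ on. The same holds for $\caR$.

The injective map $\sigma$ sends $P\caL$ into itself, hence onto itself. Likewise $\sigma^{-1}$ is a bijection of $\caR P$. Since $\sigma^{-j}(PaZ^{-j})=Z^{-j}aP$, the two spaces coincide. Since $Z^kP=Z^k$, we have $\caE=\sigma^k(\caE)\subset\caL$.

If $a\in\fA_{jd}$ and $aZ^{-j}=0$, then $az^k=0$ in $\fA$, so $\pi_\uu(a)=0$. Hence $\chi$ is well defined on $\caL$. It satisfies $\chi(axZ^{-j})=\pi_\uu(a)\chi(x)$ for $a\in\fA_{jd}$ and $x\in\caL$. This gives $\chi\circ\sigma=\chi$ and $\chi(Px)=\chi(Z^kxZ^{-k})=\chi(x)$.

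For $x=aZ^{-j}$ and $y\in\caE$ we have $xy=a\sigma^{-j}(y)Z^{-j}\in\caL$. This proves the module property and the multiplicativity of $\chi$. The module $\caR$ is treated symmetrically.

Finally, let $g\ge k^2+k$ and write $y=aZ^{-(g-k)}$ with $a\in\fA_{(g-k)d}$. Then $yZ^g=aZ^k\in\caK_{gd}(\vv)$. Now use $[y]_i=[y]_gz^{i-g}$ and Lemma \ref{lem:exp}.
\end{proof}

For a linear map $\varphi$ on $\caL$ and $a\in\fA_{jd}$, $j\ge1$, put
\begin{equation}\label{eq:act}
(\varphi\cdot a)(x)=\varphi(axZ^{-j}).
\end{equation}
This is a right action of $\fA'$. For $x\in\caL$ and $y\in\caE$ we have
\begin{equation}\label{eq:act2}
axyZ^{-j}=(axZ^{-j})\sigma^j(y),\qquad(\varphi\cdot z^j)(x)=\varphi(\sigma^j(Px))\quad(j\ge k).
\end{equation}

\begin{lem}\label{lem:ztz}
If B1 holds, there are $C_1>1$ and $0<s_1<1$ such that
\[
\nn{z^itz^i}\le C_1^ps_1^i\nn t\qquad(p\ge1,\ t\in\fJ_{pd},\ i\ge g).
\]
\end{lem}

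\begin{proof}
The element $y=PtZ^{-p}$ belongs to $\ker\chi$, and $\nn y\le C^p\nn t$. The matrix of $z^itz^i$ is $Z^iyZ^{i+p}$. By B1, $\ker\chi$ has a basis consisting of products $y^-y'$ and $y'y^+$ with $y^\pm\in\caE^\pm$ and $y'\in\caE$. For these, $Z^iyZ^{i+p}$ is the matrix of
\[
[\sigma^i(y^-)]_i\,[y']_{i+p}\qquad\text{and}\qquad
z^{i-g}[\sigma^g(y')]_g\,z^{i+p-g}[\sigma^{-(i+p-g)}(y^+)]_g ,
\]
respectively. Both have norm at most $C(i+p)^Cs^i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:loc}]
Assume B1. Choose $0<\eta<1$ with $s_2:=C_1^{2\eta}s_1^{1-\eta}<1$. Let $t\in\fJ_{m_0}$, and let $x,y$ be monomials of degree $jd$ with $j$ large. View $x$ and $y$ as strings of $j$ blocks of length $d$, numbered outwards from $t$ in the product $xty$.

Put $j_q=\lfloor\eta^qj\rfloor$. For $0\le q\le4\kappa$, let the $q$-th shell consist of the blocks on both sides whose number lies in $(j_{q+1},j_q]$. The factors $c_i$ of $x$ and $y$ occupy at most $4\kappa$ blocks. So some shell $q$ contains only factors $z$. Then
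\[
xty=x'z^i(x''ty'')z^iy',\qquad i=j_q-j_{q+1},
\]
where $x',x'',y',y''$ are monomials and $x'',y''$ have degree $j_{q+1}d$. Lemmas \ref{lem:exp} and \ref{lem:ztz} give
\[
\nn{xty}\le Cj^Cs_2^{\eta^{4\kappa}j}\nn t .
\]
By Lemma \ref{lem:exp}, it follows that $\nn{xty}\le Cs^j\nn x\nn t\nn y$ for all $x,y\in\fA_{jd}$.

The range of $b_1$ maps into $\fJ_{m_0}$. The operator $G_{[1-jd,m_0+jd]}b_1$ vanishes on the orthogonal complement of $\caD_{jd}\otimes\Ran b_1\otimes\caD_{jd}$. On this space, which has bounded dimension, it is the multiplication map $x\otimes t\otimes y\mapsto xty$. Hence $\varepsilon(jd)\le Cs^j$.

Now assume that B1 fails. The space $\caE_1=\caE^-\caE+\caE\caE^+$ is a proper $\sigma$-invariant subspace of $\ker\chi$, and it contains $\caE^\pm$. So there are $t\in\ker\chi\setminus\caE_1$ and $|\lambda|=1$ with $\sigma(t)-\lambda t\in\caE_1$. Choose a functional $\varphi_0$ on $\caE$ with $\varphi_0(\caE_1)=0$ and $\varphi_0(t)=1$. Put $\varphi(x)=\varphi_0(Px)$ for $x\in\caL$.

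By \eqref{eq:act2}, the functionals on $\caL$ that vanish on $\caL\caE^+$ form an $\fA'$-module on which $z$ has spectral radius at most $1$. This module contains $\varphi$. Lemma \ref{lem:exp} therefore gives
\[
|\varphi(aZ^{-j})|=|(\varphi\cdot a)(P)|\le Cj^C\nn a\qquad(a\in\fA_{jd}).
\]
Apply this to $a=z^j[t]_gz^j$, for which $\varphi(aZ^{-2j-g})=\varphi_0(\sigma^j(t))=\lambda^j$. As a vector of $\caD_{gd}$, the element $[t]_g$ is orthogonal to $\caG_{gd,\uu}$. Using $\nn{z^j}\le Cj^\kappa$ and then \eqref{eq:bgap}, and enlarging $C$ at each step, we get
\[
1\le Cj^C\nn{z^j[t]_gz^j}\le Cj^C\nn{(1-B_{[1,gd]})G_{[1-jd,gd+jd]}}\le Cj^C\varepsilon(jd).
\]
Both assertions extend from multiples of $d$ to all $l$ by monotonicity.
\end{proof}

\section{The edge spaces}\label{sec:edge}

We use the standard half-chain representations of finitely correlated states; see \cite{BJKW,M,O2}. Let $\caH_\alpha$ be the Hilbert inductive limit of the spaces $F_N\otimes U_{\theta^N\alpha}$ under the isometries induced by $\eta\mapsto\sum_\mu\psi_\mu\otimes u_\mu^*\eta$. Let $Q_N$ be the projection onto the $N$-th of these spaces. The algebra $\caA_{[1,\infty)}$ acts on $\caH_\alpha$, and $Q_N$ commutes with $\caA_{[1,N]}$. Put
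\[
\caV_\alpha=\{\xi\in\caH_\alpha\mid G_{[1,N]}\xi=\xi\text{ for all }N\}.
\]

For the other end, give row vectors the norm $(\zeta\rho\zeta^*)^{1/2}$. Let $\caH'_\alpha$ be the limit of the spaces $U^*_{\theta^{-N}\alpha}\otimes F_N$ under the isometries induced by $\zeta\mapsto\sum_\mu\zeta u_\mu^*\otimes\psi_\mu$. Define $Q'_N$ and $\caV'_\alpha$ in the same way. This is the previous construction for the reflected chain, that is, for the transposed tuple.

In this section we prove the following proposition. It needs neither B1 nor B2.

\begin{prop}\label{prop:edge}
We have $\dim\caV_\alpha=\ell_\alpha$, and $\nn{(1-Q_N)\xi}\le Cs^N\nn\xi$ for $\xi\in\caV_\alpha$. The same holds for $\caV'_\alpha$, $r_\alpha$ and $Q'_N$.
\end{prop}

By reflection it suffices to treat $\caV_\alpha$. The space $U_\alpha^*$ is a right $\fA'$-module through $\pi_\uu$. Consider a finite dimensional right $\fA'$-module $W\supset U^*_\alpha$ such that $z$ has spectral radius $<1$ on $W/U_\alpha^*$. Then $\varphi\cdot z^j$ converges exponentially fast to $\Pi\varphi$, where $\Pi$ is a projection onto $U_\alpha^*$. We call $W$ an \emph{edge module} if, in addition, $\Pi(\varphi\cdot\fA')=0$ implies $\varphi=0$.

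\begin{lem}\label{lem:em}
The dual space $\caV_\alpha^*$ and the space $W_\alpha$ are edge modules. The decay estimate of Proposition \ref{prop:edge} holds.
\end{lem}

\begin{proof}
We have $Q_N\caV_\alpha\subset\caD_N\otimes U$, and $Q_N\to1$ strongly. So $\caV_\alpha$ is finite dimensional. It contains $U_\alpha$.

For $a\in F_{jd}$, let $S_a^*$ be contraction with $a$ in the first factor of $\caH_\alpha=F_{jd}\otimes\caH_\alpha$. It preserves $\caV_\alpha$, vanishes there if $a\in\fI$, and equals $\pi_\uu(a)^*$ on $U_\alpha$. So $\langle\xi|\cdot a=\langle S^*_a\xi|$ makes $\caV_\alpha^*$ a right $\fA'$-module containing $U^*_\alpha$. Moreover,
\[
\nn{(1-Q_{(i+j)d})\xi}^2=\sum_{|w|=id}\nn{(1-Q_{jd})S_{\psi_w}^*\xi}^2 .
\]
Put $\delta_j=\nn{(1-Q_{jd})|_{\caV_\alpha}}$. Since $1-Q_{jd}$ kills $U_\alpha$, the identity gives $\delta_{i+j}\le\delta_i\delta_j$. As $\delta_j\to0$, the decay is exponential.

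On the quotient by $U^*_\alpha$, the element $z^j$ acts with norm at most $\nn{z^j}\delta_j$. So the spectral radius of $z$ there is less than $1$. On $\ker\Pi$ the norm is equivalent to the quotient norm. Hence $\Pi(\langle\xi|\cdot\fA')=0$ implies
\[
\nn\xi^2=\sum_{|w|=jd}\nn{S^*_{\psi_w}\xi}^2\le C\delta_j^2\nn\xi^2\qquad\text{for all }j,
\]
and so $\xi=0$.

The space $W_\alpha$ is invariant under \eqref{eq:act}, by \eqref{eq:act2}. It contains $U_\alpha^*$ as the maps $\zeta\chi(\cdot)$. The subspace $\{\varphi\mid\varphi(P)=0\}$ is a $z$-invariant complement, and its elements vanish on $\caE^0\oplus\caE^+$. By \eqref{eq:act2}, $\varphi\cdot z^j\to0$ on this complement. So $\Pi\varphi=\varphi(P)$ and $\Pi(\varphi\cdot a)=\varphi(aZ^{-j})$. These values determine $\varphi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:edge}]
By Lemma \ref{lem:em}, it is enough to inject an arbitrary edge module $W$ into $\caV_\alpha^*$ and into $W_\alpha$.

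For $\varphi\in W$ put
\[
\xi_j(\varphi)=\sum_{|w|=jd}\psi_w\otimes\bigl(\Pi(\varphi\cdot\psi_w)\bigr)^*\in\caH_\alpha .
\]
The components of $\xi_{j+1}-\xi_j$ are the adjoints of
\[
\Pi(\varphi\cdot\psi_w\cdot\psi_{w'})-\Pi(\varphi\cdot\psi_w)u_{w'},\qquad|w|=jd,\ |w'|=d .
\]
These depend only on the class of $\varphi\cdot\psi_w$ in $W/U_\alpha^*$. By Lemma \ref{lem:exp}, $\nn{\xi_{j+1}-\xi_j}$ is exponentially small.

The limit $\xi(\varphi)$ satisfies $S_a^*\xi(\varphi)=\xi(\varphi\cdot a)$. Taking $a\in\fI$ shows that $\xi(\varphi)\in\caV_\alpha$. The kernel of $\xi$ is a submodule that meets $U_\alpha^*$ trivially. For $\varphi$ in this kernel, $\Pi(\varphi\cdot a)=\lim_j\varphi\cdot az^j$ lies both in the kernel and in $U_\alpha^*$. Hence it vanishes for all $a$, and $\varphi=0$.

Next put $\tilde\varphi(aZ^{-j})=\Pi(\varphi\cdot a)$ for $a\in\fA_{jd}$. This is well defined on $\caL$, for the same reason as $\chi$, and $\varphi\mapsto\tilde\varphi$ is injective. Let $x=aZ^{-j}$ and $y\in\caE^0\oplus\caE^+$. The elements $c_i=[\sigma^{-i-j}(y)]_g$ grow at most polynomially in $i$, and $\pi_\uu(c_i)=\chi(y)$. Since $xy=aZ^ic_iZ^{-i-j-g}$,
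\[
\tilde\varphi(xy)=\Pi(\varphi\cdot az^ic_i)=\Pi(\varphi\cdot a)\chi(y)+O(i^Cs^i).
\]
Letting $i\to\infty$ gives $\tilde\varphi\in W_\alpha$.
\end{proof}

\section{The low-lying spectrum}\label{sec:spec}

In the next two subsections $h=1-G_{[1,m]}$ and $H_N=H^{m,\vv}_N$. The intersection property is not assumed.

\subsection{The case where B1 fails}

The bound $N^{-2}$ is familiar for gapless frustration-free chains \cite{GM}, and W-type excitations of MPS appear in \cite{FG}. We use wave packets in the position of the leftmost defect.

\begin{prop}\label{prop:gapless}
If B1 fails, then for all $m$ and $p$ we have $\lambda_p(H_N)\le C_pN^{-2}$ for large $N$.
\end{prop}

\begin{lem}\label{lem:dens}
If B1 fails, there are $c_1,c_2>0$ with the following property. For each $N$ there is $D\ge0$, supported in $\caD_N$, such that $f(x)=\Tr D(1-B_{[1,x]})$ satisfies
\[
c_1x\le f(x)\le c_2x\qquad(2m_0\le x\le N).
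\]
\end{lem}

\begin{proof}
Take $l\ge4N$ large. By Proposition \ref{prop:loc} there is a unit vector $\psi\in\Ran G_{[-l,l+m_0-1]}$ such that $\beta(y)=\ip\psi{b_y\psi}$ satisfies $\beta(0)\ge l^{-C}$. Let $D_y$ be its reduced density matrix on $[y+1,y+N]$, shifted to $[1,N]$. Put
\[
S=\sum_{|y|\le l/4}e^{-|y|/2N}\beta(y)\ge l^{-C},\qquad
D=S^{-1}\sum_{|y|\le l/2}e^{-|y|/2N}D_y .
\]
For $1\le x\le N-m_0+1$ we have
\[
e^{-1/2}\le\Tr Db_x\le e^{1/2}\bigl(1+2lS^{-1}e^{-l/8N}\bigr).
\]
So $\frac12\le\Tr Db_x\le2$ once $l$ is large enough. The upper bound on $f$ follows from \eqref{eq:bgap}.

By \eqref{eq:nil}, a product of $\kappa$ projections $b_y$ with disjoint supports in $[1,x]$ annihilates $\caD_x$. The $b_y$ with $y$ in one residue class modulo $m_0$ commute. So their sum has expectation at most $\kappa$ in every unit vector of $\caD_x$. Apply this to $(1-B_{[1,x]})\phi\in\caD_x$, where $\phi\in\caD_x$. We get
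\[
\sum_{y\le x-m_0+1}\nn{b_y\phi}^2\le\kappa m_0\nn{(1-B_{[1,x]})\phi}^2 .
\]
The restriction of $D$ to $[1,x]$ is supported in $\caD_x$. Hence $\kappa m_0f(x)\ge(x-m_0+1)/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gapless}]
Write $B_x=B_{[1,x]}$ and $B_0=1$. These projections decrease in $x$. For a real function $\vartheta$ with $\vartheta(0)=\vartheta(N)=0$ put
\[
O_\vartheta=\sum_{x=1}^{N-1}\vartheta(x)(B_x-B_{x+1})=\sum_{x=1}^N\bigl(\vartheta(x)-\vartheta(x-1)\bigr)B_x .
\]
Let $\psi\in\caD_N$. Then $h_yB_x\psi=0$ for $x<y$, because $h_y$ commutes with $B_x$. Also $h_yB_x=0$ for $x\ge y+m-1$. For the remaining $x$,
\[
\nn{h_yB_x\psi}=\nn{h_y(B_{y-1}-B_x)\psi}\le\nn{(B_{y-1}-B_{y+m-1})\psi} .
\]
Summing over $y$ gives
\begin{equation}\label{eq:ims}
\ip{O_\vartheta\psi}{H_NO_\vartheta\psi}\le m^3\operatorname{Lip}(\vartheta)^2\nn{(1-B_N)\psi}^2 .
\end{equation}

Fix an integer $J\ge2c_2/c_1$, and put $M_i=\lfloor N(8J)^{-i}\rfloor$ for $1\le i\le p$. Choose $\vartheta_i$ equal to $1$ on $[M_i,JM_i]$, zero outside $(M_i/2,2JM_i)$, with Lipschitz constant at most $2/M_i$. For large $N$ these functions have disjoint supports. With $D$ from Lemma \ref{lem:dens},
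\[
\Tr DO_{\vartheta_i}^2\ge f(JM_i)-f(M_i)\ge c_2M_i,\qquad
\Tr DO_{\vartheta_i}H_NO_{\vartheta_i}\le4m^3c_2NM_i^{-2},
\]
where the second bound is \eqref{eq:ims}. So the range of $O_{\vartheta_i}$ contains a unit vector of energy at most $4m^3NM_i^{-3}$. These $p$ vectors are orthogonal. On their span the energy is at most $p$ times the largest of their energies. The min-max principle completes the proof.
\end{proof}

\subsection{The case where B1 holds}

\begin{prop}\label{prop:gapped}
If B1 holds, then for every sufficiently large $m$ there are $\gamma,C>0$ and $0<s<1$ such that $\lambda_{\nu(N)}(H_N)\le Cs^N$ and $\lambda_{\nu(N)+1}(H_N)\ge\gamma$ for large $N$.
\end{prop}

We first compare $H_N$ with the bulk Hamiltonian. The use of local indistinguishability for a relative bound is in the spirit of \cite{MZ}. Here no lower bound on the local gaps of $H_N$ is needed.

\begin{lem}\label{lem:key}
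If B1 holds and $m$ is large enough, then
\begin{equation}\label{eq:key}
1-B_{[R+1,N-R]}\le C(H_N+s^R)\qquad(R\ge0,\ N\ge2R+m).
\end{equation}
\end{lem}

\begin{proof}
By Proposition \ref{prop:loc} we can fix $l\ge1$ with $8(2l+1)\varepsilon(l)^2\le\gamma_0$. Let $m\ge m_0+2l$. Let $\psi\in F_N$ be a unit vector. For $1\le x\le N-m_0+1$ put
\[
\beta(x)=\nn{b_x\psi}^2,\qquad\delta(x)=\min\{x-1,\,N-m_0+1-x\}.
\]
If $\delta(x)\ge l$, then $\Lambda_x=[x-l,x+m_0-1+l]$ lies in $[1,N]$, and
\[
b_x=b_xG_{\Lambda_x}(1-B_{\Lambda_x})+b_x(1-G_{\Lambda_x}).
\]
By \eqref{eq:bgap} and the choice of $l$,
\begin{equation}\label{eq:sub}
\beta(x)\le\frac1{4(2l+1)}\sum_{|y-x|\le l}\beta(y)+2\ip\psi{(1-G_{\Lambda_x})\psi}.
\end{equation}
Each $\Lambda_x$ lies in an interval of length $m$ inside $[1,N]$. Hence $\sum_x(1-G_{\Lambda_x})\le mH_N$.

Put $w(x)=\min\{1,2^{(\delta(x)-R)/l}\}$. Then $w(x)\le2w(y)$ for $|x-y|\le l$. Multiply \eqref{eq:sub} by $w(x)$ and sum. At most $2l$ values of $x$ have $\delta(x)<l$, and for them $w(x)\beta(x)\le2^{1-R/l}$. We obtain
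\[
\sum_xw(x)\beta(x)\le\frac12\sum_xw(x)\beta(x)+2m\ip\psi{H_N\psi}+4l\,2^{-R/l}.
\]
Now $w(x)=1$ whenever $b_x$ is supported in $[R+1,N-R]$. So \eqref{eq:bgap} gives the claim.
\end{proof}

Next we glue the two ends together. Put
\[
\caH^{(N)}=\bigoplus_\alpha\caH_\alpha\otimes\caH'_{\theta^N\alpha},\qquad
\caV^{(N)}=\bigoplus_\alpha\caV_\alpha\otimes\caV'_{\theta^N\alpha}.
\]
These spaces depend only on $N$ modulo $d$, and $\dim\caV^{(N)}=\nu(N)$ by Proposition \ref{prop:edge}.

Let $q_R=\bigoplus_\alpha Q_R\otimes Q'_R$. Its range is $F_R\otimes\caM_{N-2R}\otimes F_R$, where the middle factor has the inner product $\Tr(\rho X^*Y)$. Define
\[
V_{N,R}=1\otimes\Gamma_{N-2R,\uu}\otimes1:\ \Ran q_R\to F_N .
\]
These maps have three properties.
\begin{enumerate}
\item The range of $V_{N,R}$ is $\Ran B_{[R+1,N-R]}$, and $\nn{V_{N,R}^*V_{N,R}-1}\le Cs^{N-2R}$ by \eqref{eq:gram}.
\item $V_{N,R+1}$ extends $V_{N,R}$. This follows from
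\[
\Gamma_{M+2,\uu}(X)=\sum_{\mu,\mu'}\psi_\mu\otimes\Gamma_{M,\uu}(u_\mu^*Xu_{\mu'}^*)\otimes\psi_{\mu'} .
\]
\item $V_{N,R}$ intertwines the observables on the first $R$ sites, and those on the last $R$ sites.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop:gapped}]
Fix $R$ with $Cs^R<1$ in \eqref{eq:key}. Then $B_{[R+1,N-R]}$ is injective on $\ker H_N$, so $\dim\ker H_N$ is bounded.

Let $\caV_\alpha^m$ be the common kernel of all $h_x$, $x\ge1$, in $\caH_\alpha$. Since $Q_N\caV_\alpha^m\subset\ker H_N\otimes U$, this space is finite dimensional. The spaces $\caV_\alpha^m$ decrease in $m$, and their intersection is $\caV_\alpha$. So $\caV^m_\alpha=\caV_\alpha$ for all large $m$, and likewise at the other end. Fix such an $m$.

For the upper bound, let $R=\lfloor N/4\rfloor$. For $\xi\in\caV^{(N)}$ put $\psi=V_{N,R}q_R\xi$. By Proposition \ref{prop:edge}, the map $\xi\mapsto\psi$ is isometric up to an error $Cs^N$. The terms $h_x$ supported in $[R+1,N-R]$ annihilate $\psi$. For $x\le R$,
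\[
h_x\psi=V_{N,R+m}\,h_x(q_R-1)\xi ,
\]
which is exponentially small in $N$. The same holds at the other end. The vectors $\psi$ therefore form a space of dimension $\nu(N)$ on which the energy is at most $Cs^N$.

Suppose that the lower bound fails. Then, along a sequence of $N$ in one residue class modulo $d$, there are $\nu(N)+1$ orthonormal vectors $\psi_N^{(i)}$ whose energies tend to zero. Define $\xi_{N,R}^{(i)}\in\Ran q_R$ by
\[
V_{N,R}\,\xi^{(i)}_{N,R}=B_{[R+1,N-R]}\psi_N^{(i)} .
\]
Each $\Ran q_R$ is finite dimensional. So, along a diagonal subsequence, $\xi^{(i)}_{N,R}\to\xi_R^{(i)}$ for every $R$.

By \eqref{eq:key} and properties 1 and 2,
\[
\nn{\xi_R^{(i)}-\xi_{R'}^{(i)}}\le Cs^{R/2}\quad(R'\ge R),\qquad
|\ip{\xi_R^{(i)}}{\xi_R^{(j)}}-\delta_{ij}|\le Cs^{R/2}.
\]
So the $\xi^{(i)}_R$ converge, as $R\to\infty$, to orthonormal vectors $\xi^{(i)}$.

For $R\ge x+m$, the term $h_x$ commutes with $B_{[R+1,N-R]}$. By property 3,
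\[
\nn{h_x\xi^{(i)}_R}\le\limsup_N\nn{h_x\psi^{(i)}_N}=0 .
\]
The same holds at the other end. Thus all $\xi^{(i)}$ belong to $\caV^{(N)}$, which has dimension $\nu(N)$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:tri}}

\begin{proof}[Proof of Theorem \ref{thm:tri}]
For large $m$ we have $\ker H^h_m=\caG_{m,\vv}$. So $H_m^h$ lies between two positive multiples of $1-G_{[1,m]}$. Summing over translates gives
\[
C^{-1}H_N^{m,\vv}\le H_N^h\le CH_N^{m,\vv}\qquad(N\ge m).
\]
Now (i) and (ii) follow from Propositions \ref{prop:gapless} and \ref{prop:gapped} and the min-max principle.

In case (i), take $p$ larger than the degeneracy to see that $H^h$ is not gapped. In case (ii), $\dim\caK_N(\vv)=\dim\ker H_N^h\le\nu(N)$ for large $N$. The gap is at least $\gamma$ when equality holds, and at most $Cs^N$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
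Assume (a), and take $m$ as in Proposition \ref{prop:gapped}. For large $N$, the space $\ker H_N^{m,\vv}$ contains $\caG_{N,\vv}$ and has dimension at most $\nu(N)$. By B2 the two spaces are equal for all $N\ge m'$, for some $m'\ge m$. Since
\[
\caG_{N,\vv}\subset\ker H_N^{m',\vv}\subset\ker H_N^{m,\vv}\qquad(N\ge m'),
\]
we get $m_\vv\le m'$.

Whenever $m_\vv\le m<\infty$, the tuple $\vv$ represents $1-G_{[1,m]}$. So Theorem \ref{thm:tri} gives both (a)$\Rightarrow$(b) and (c)$\Rightarrow$(a). The implication (b)$\Rightarrow$(c) is trivial.
\end{proof}

\section{The ground state structure and the decision problem}\label{sec:gs}

\subsection{Edge states and bulk states}

\begin{lem}\label{lem:irr}
The von Neumann algebra generated by $\caA_{[1,\infty)}$ on $\bigoplus_\alpha\caH_\alpha$ is $\bigoplus_\alpha B(\caH_\alpha)$.
\end{lem}

\begin{proof}
Let $Y\in\bigoplus_\alpha B(Q_R\caH_\alpha)$. It acts as $Y\otimes1$ on
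\[
F_R\otimes\caM_M=\bigoplus_\alpha Q_R\caH_\alpha\otimes U^*_{\theta^{R+M}\alpha}.
\]
Put $Y_M=(1\otimes\Gamma_{M,\uu})(Y\otimes1)(1\otimes\Gamma_{M,\uu})^*\in\caA_{[1,R+M]}$, where the adjoint refers to the inner product $\Tr(\rho X^*Y)$.

At level $R+M$, a vector $\eta\in Q_R\caH_\alpha$ is represented by $\sum_i(1\otimes\Gamma_{M,\uu})(\eta\otimes f_i^*)\otimes f_i$, where $f_i$ is an orthonormal basis of $U_{\theta^{R+M}\alpha}$. By \eqref{eq:gram}, $Y_M\eta\to Y\eta$ and $\limsup_M\nn{Y_M}\le\nn Y$. So the von Neumann algebra contains an operator of norm at most $\nn Y$ that agrees with $Y$ on $\bigoplus_\alpha Q_R\caH_\alpha$. Apply this to the compressions of a given element of $\bigoplus_\alpha B(\caH_\alpha)$, and let $R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gs}]
A state belongs to $\caS_\Lambda(h)$ exactly when it gives expectation $1$ to $G_{\Lambda'}$ for every finite interval $\Lambda'\subset\Lambda$.

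(ii) Identify $\Mat_{\ell_\alpha}$ with $B(\caV_\alpha)$, and put $\Xi(D)(O)=\sum_\alpha\Tr(D_\alpha O)$. This is a state in $\caS_{[1,\infty)}(h)$. Injectivity and the statement on factor states follow from Lemma \ref{lem:irr}.

Let $\omega\in\caS_{[1,\infty)}(h)$, and let $\varrho_N$ be its density matrix on $[1,N]$. By \eqref{eq:key}, $\varrho_N$ is within $Cs^{R/2}$ in trace norm of its compression by $B_{[R+1,N-R]}$. Write this compression as $V_{N,R}\tilde\varrho_NV_{N,R}^*$. Tracing out the right factors of $\tilde\varrho_N$ gives a positive element of $\bigoplus_\alpha B(Q_R\caH_\alpha)$, of bounded trace. Let $N\to\infty$ along a subsequence on which these elements converge. By properties 1--3 of $V_{N,R}$, the limit defines a normal functional within $Cs^{R/2}$ of $\omega$ in norm.

As $R$ is arbitrary, $\omega$ is normal on $\bigoplus_\alpha B(\caH_\alpha)$. Its density matrix is supported in $\bigoplus_\alpha\caV_\alpha$, because $\omega(G_{[1,N]})=1$ for all $N$. So $\Xi$ is onto.

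(iii) For $O\in\caA_{[1,\infty)}$, let $\hat O\in\caM_0$ be its compression to $U=\bigoplus_\alpha Q_0\caH_\alpha$. Put $\omega_\alpha(O)=\Tr(\rho e_\alpha\hat O)$. The compression of $\tau_N(O)$ is $T^N(\hat O)$. Hence $\omega_\alpha\circ\tau_1=\omega_{\theta\alpha}$, and this relation extends $\omega_\alpha$ to $\caA_{\mathbb Z}$.

Let $R=\lfloor N/2\rfloor$. By Proposition \ref{prop:edge}, replacing $D_\alpha$ by $Q_RD_\alpha Q_R$ causes an exponentially small error. On $F_R\otimes U_{\theta^R\alpha}$, the operator $\tau_N(O)$ compresses to $1\otimes T^{N-R}(\hat O)$. Now apply \eqref{eq:T}.

(i) The $\omega_\alpha$ belong to $\caS_{\mathbb Z}(h)$. They are linearly independent by (ii), and \eqref{eq:T} gives exponential decay of correlations. Let $\omega\in\caS_{\mathbb Z}(h)$. Apply (iii) to its restriction to $[1-N,\infty)$, and let $N\to\infty$. This shows that $\omega$ lies in the convex hull of the $\omega_\alpha$.

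(iv) Consider the trial space in the proof of Proposition \ref{prop:gapped}. It has dimension $\nu(N)$ and energy at most $Cs^N$. By Theorem \ref{thm:tri}, its projection is exponentially close to the spectral projection of $H^h_N$ for the lowest $\nu(N)$ eigenvalues. The map $V_{N,R}q_R$ from $\caV^{(N)}$ onto the trial space is isometric up to $Cs^N$, and $V_{N,R}q_R$ intertwines the action of $\caA_{[1,R]}$. The normalized trace on $\caV^{(N)}$ gives the stated state.
\end{proof}

\subsection{Proof of Corollary \ref{cor:dec}}

Enumerate all data $z,p,c_i,\vv',K$ with algebraic coefficients, where $z$ and the $c_i$ are homogeneous and $c_1=z^p$. Stop when \eqref{eq:cert1} and \eqref{eq:cert2} hold. Each test is linear algebra in finitely many degrees of $\fA$.

For fixed degrees, these conditions amount to the solvability of a finite polynomial system with algebraic coefficients. Lemma \ref{lem:cover} provides a complex solution, so the Nullstellensatz provides an algebraic one. Hence the search terminates. The conclusion of Lemma \ref{lem:cover} holds for the data found, since its proof uses only \eqref{eq:cert1} and \eqref{eq:cert2} from that point on.

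By the effective part of (F4), we can compute the residue classes and the vectors $X_N$ in the proof of Theorem \ref{thm:rep}. We can also compute a length from which on the minors of order $r+1$ vanish. We set the earlier terms to zero and omit the finitely supported sequences. The construction then gives an explicit tuple $\vv$ with $\caG_{N,\vv}\subset\caD_N$ for all $N$, and with equality for large $N$. We do not need to know the exceptional $N$.

This tuple represents $h$. The objects $\uu,z,\caL,\caR,\caE$, Condition B1 and the function $\nu$ are computed by linear algebra over the algebraic numbers. Finally, (F4) computes the eventual values of $\dim\caK_N(\vv)=\operatorname{rank}\Gamma^*_{N,\vv}\Gamma_{N,\vv}$ on residue classes, which decides B2. Theorem \ref{thm:tri} completes the proof.\qed

\appendix
\section{Notations}\label{app:not}

The letters $C>0$ and $0<s<1$ denote constants that may change from line to line. They may depend on the fixed tuples, modules and interactions, and on $d$ and $z$. They never depend on lengths, positions, vectors or observables. A product of subspaces of an algebra means the linear span of the products. We write $\Mat_k$ for the $k\times k$ matrices, $e_{ij}$ for the matrix units, $|w|$ for the length of a word, and $x_+=\max\{x,0\}$. Inner products are linear in the second variable. Intervals are intervals of $\mathbb Z$.

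\section{Quoted results}\label{app:facts}

\begin{description}
\item[(F1)] \cite{EH,FNW} An irreducible tuple is equivalent to one with $\sum_\mu u_\mu u_\mu^*=1$. The map $T$ then has a unique invariant density matrix, and it is strictly positive. There are mutually orthogonal projections $e_a$, $a\in\mathbb Z/p$, with sum $1$ and commuting with this density, such that $u_\mu=\sum_ae_au_\mu e_{a+1}$. Their span is the span of the eigenvectors of $T$ with eigenvalue of modulus one.

\item[(F2)] \cite[Lemma 2.14]{O1} If some $\caK_d(\vv)$ contains an invertible $X$ with $X^{-1}\caK_{N+d}(\vv)\subset\caK_N(\vv)$ for all large $N$, then $m_\vv<\infty$.

Nachtergaele's martingale method (\cite{N}; see \cite[Theorem 2.2]{O1}) gives the following. Suppose that $m_\vv\le m<\infty$ and
\[
\nn{G_{[N-l+2,N+1]}(G_{[1,N]}-G_{[1,N+1]})}\le Cs^l
\]
for all large $l$ and all $N\ge2l$. Then $\gamma(1-G_{[1,N]})\le H_N^{m,\vv}$ for some $\gamma>0$ and all $N\ge m$.

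\item[(F3)] A finitely generated algebra of Gelfand--Kirillov dimension one satisfies a polynomial identity \cite{SSW}. This applies to $\fA$, since $\dim\fA_N$ is bounded. A finitely generated complex algebra with a polynomial identity has only finite dimensional irreducible representations, and its Jacobson radical is nilpotent. The first statement is a consequence of Kaplansky's theorem, and the second is the Razmyslov--Kemer--Braun theorem \cite{Br}; see \cite{Ro} for both.

\item[(F4)] A sequence $f_N\in F_N$ is \emph{rational} if $f_N=\sum_{|w|=N}\ip\eta{t_w\zeta}\psi_w$ for a fixed tuple $t$ and fixed vectors $\eta,\zeta$. Rationality is preserved by sums, by changing finitely many terms, by $f_N\mapsto f_{N-|w|}\otimes\psi_w$, and by multiplication with a linear recurrence sequence. Linear recurrence sequences are closed under sums, products and convolutions. See \cite{BR}.

By the Skolem--Mahler--Lech theorem \cite{Le}, for each complex linear recurrence sequence there is $p$ such that, on each class modulo $p$, the sequence is eventually zero or eventually nonzero. For algebraic data one can compute $p$, the classes of the first kind, and a point from which on the sequence vanishes on them \cite{BM}.
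\end{description}

\begin{thebibliography}{BCLP}
\bibitem[BN]{BN} S.~Bachmann, B.~Nachtergaele, Product vacua with boundary states and the classification of gapped phases, Commun. Math. Phys. 329 (2014); arXiv:1212.3718.
\bibitem[BCLP]{BCLP} J.~Bausch, T.~Cubitt, A.~Lucia, D.~P\'erez-Garc\'ia, Undecidability of the spectral gap in one dimension, Phys. Rev. X 10 (2020); arXiv:1810.01858.
\bibitem[BM]{BM} J.~Berstel, M.~Mignotte, Deux propri\'et\'es d\'ecidables des suites r\'ecurrentes lin\'eaires, Bull. Soc. Math. France 104 (1976).
\bibitem[BR]{BR} J.~Berstel, C.~Reutenauer, \emph{Noncommutative Rational Series with Applications}, Cambridge University Press, 2011.
\bibitem[BJKW]{BJKW} O.~Bratteli, P.~Jorgensen, A.~Kishimoto, R.~Werner, Pure states on $\mathcal O_d$, J. Operator Theory 43 (2000).
\bibitem[Br]{Br} A.~Braun, The nilpotency of the radical in a finitely generated PI ring, J. Algebra 89 (1984).
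\bibitem[BG]{BG} S.~Bravyi, D.~Gosset, Gapped and gapless phases of frustration-free spin-$\frac12$ chains, J. Math. Phys. 56 (2015); arXiv:1503.04035.
\bibitem[EH]{EH} D.~Evans, R.~H{\o}egh-Krohn, Spectral properties of positive maps on $C^*$-algebras, J. London Math. Soc. 17 (1978).
\bibitem[FNW]{FNW} M.~Fannes, B.~Nachtergaele, R.~Werner, Finitely correlated states on quantum spin chains, Commun. Math. Phys. 144 (1992).
\bibitem[FG]{FG} C.~Fern\'andez-Gonz\'alez, N.~Schuch, M.~Wolf, J.~I.~Cirac, D.~P\'erez-Garc\'ia, Frustration free gapless Hamiltonians for matrix product states, arXiv:1210.6613.
\bibitem[FAPC]{FAPC} M.~Florido-Llin\`as, \'A.~Alhambra, D.~P\'erez-Garc\'ia, J.~I.~Cirac, Uniform matrix product states with a boundary, arXiv:2512.11968.
\bibitem[GTM]{GTM} J.~Garre-Rubio, A.~Turzillo, A.~Moln\'ar, MPS stability and the intersection property, arXiv:2501.17109.
\bibitem[GM]{GM} D.~Gosset, E.~Mozgunov, Local gap threshold for frustration-free spin systems, J. Math. Phys. 57 (2016).
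\bibitem[Le]{Le} C.~Lech, A note on recurring series, Ark. Mat. 2 (1953).
\bibitem[M]{M} T.~Matsui, Boundedness of entanglement entropy and split property of quantum spin chains, arXiv:1109.5778.
\bibitem[MZ]{MZ} S.~Michalakis, J.~Zwolak, Stability of frustration-free Hamiltonians, Commun. Math. Phys. 322 (2013).
\bibitem[N]{N} B.~Nachtergaele, The spectral gap for some spin chains with discrete symmetry breaking, Commun. Math. Phys. 175 (1996).
\bibitem[O1]{O1} Y.~Ogata, A class of asymmetric gapped Hamiltonians on quantum spin chains and its characterization I, arXiv:1510.07753.
\bibitem[O2]{O2} Y.~Ogata, A class of asymmetric gapped Hamiltonians on quantum spin chains and its characterization II, arXiv:1510.07751.
\bibitem[O3]{O3} Y.~Ogata, A class of asymmetric gapped Hamiltonians on quantum spin chains and its characterization III, arXiv:1606.05508.
\bibitem[Pi]{Pi} D.~Piontkovski, Algebras of linear growth and the dynamical Mordell--Lang conjecture, arXiv:1706.06470.
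\bibitem[Ro]{Ro} L.~Rowen, \emph{Ring Theory}, Vol.~II, Academic Press, 1988.
\bibitem[SSW]{SSW} L.~Small, J.~T.~Stafford, R.~Warfield, Affine algebras of Gelfand--Kirillov dimension one are PI, Math. Proc. Cambridge Philos. Soc. 97 (1985).
\end{thebibliography}

\end{document}
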